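\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\CP{\mathbb{CP}}
\newcommand\E{\mathcal{E}}
\newcommand\M{\mathcal{M}}
\newcommand\F{\mathcal{F}}
\newcommand\G{\mathcal{G}}
\renewcommand\O{\mathcal{O}}
\newcommand\Ell{\mathcal{E}ll}
\newcommand\TMF{\mathrm{TMF}}
\newcommand\KO{\mathrm{KO}}
\newcommand\KU{\mathrm{KU}}
\newcommand\Sp{\mathrm{Sp}}
\DeclareMathOperator\QCoh{QCoh}
\DeclareMathOperator\Tot{Tot}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
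\DeclareMathOperator\sfl{sf}

\title[Equivariant TMF and exotic spheres]{Equivariant topological modular forms and the symmetry of exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We show that if a torus of rank $r$ acts effectively and with a fixed point on a homotopy sphere, then the class of that sphere in $\pi_*\TMF$ has filtration at least $r$ in the descent spectral sequence. We deduce that the degree of symmetry of an exotic sphere detected by $\TMF$ is bounded by a constant that does not depend on its dimension. For spheres that do not bound spin manifolds the bound is $2$, and a separate argument lowers it to $1$ in dimensions $8k+1$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Topological $K$-theory limits how symmetric a manifold can be. The classical example concerns the \emph{degree of symmetry} $N(\Sigma)$ of a homotopy $n$-sphere $\Sigma$. This is the largest dimension of a compact Lie group acting smoothly and effectively on $\Sigma$, or equivalently of the isometry group of a Riemannian metric on $\Sigma$.

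The standard sphere has $N = n(n+1)/2$, while an exotic sphere of dimension $n \geq 40$ has $N < n^2/8 + 1$ \cite{hsiang}. Much more is true if the class $\alpha(\Sigma) \in \pi_n \KO$ is non-zero, that is, if $\Sigma$ does not bound a spin manifold. Such spheres exist for all $n \geq 9$ with $n \equiv 1, 2 \pmod 8$. Using \cite{hitchin}, Lawson and Yau \cite{lawson-yau} showed that a compact connected group acting effectively on one of them is a torus, so that $N(\Sigma) \leq (n+1)/2$.

It is an old problem to decide how small $N(\Sigma)$ can be; see the survey \cite{schultz-survey}. Both of the bounds above grow with $n$, and the second says nothing about spheres that bound spin manifolds.

Many such spheres are detected one chromatic level higher, by topological modular forms \cite{bmq,belmont-shimomura}. An equivariant form of $\TMF$ was outlined by Lurie \cite{lurie} and constructed by Gepner and Meier \cite{gepner-meier}, and a good deal has since been computed. Gepner and Meier found the fixed points for tori, Chua \cite{chua} found them for $C_2$, and twisted fixed points for cyclic groups and the circle are studied in \cite{lty,bauer-meier,lin-yamashita}. The first of these computations reads
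\[
  \TMF^{\mathcal{B}S^1} = \TMF \oplus \Sigma \TMF.
\]
The second summand has no analogue for $\KO$. It is there because an elliptic curve, unlike the multiplicative group, has higher coherent cohomology. In this paper, we turn that higher cohomology into an obstruction to torus actions.

Let $\Sigma$ be an oriented homotopy sphere of dimension $n \geq 5$. It has a stable framing \cite{kervaire-milnor}, hence a class in $\pi_n \mathbb{S}$. We write
\[
  \tau(\Sigma) \in \pi_n \TMF
\]
for the image of this class. It does not depend on the framing, because the unit of $\TMF$ factors through $M\mathrm{String}$ \cite{ahr} and $\Sigma$ has a unique string structure. By the \emph{filtration} of a class in $\pi_*\TMF$ we mean its filtration $s$ in the descent spectral sequence $H^s(\M; \omega^j) \Rightarrow \pi_{2j - s} \TMF$.

\begin{theorem}\label{thm:main}
  Let a torus of rank $r$ act smoothly and effectively on a homotopy sphere $\Sigma$ of dimension $n \geq 5$. If $n$ is even, or if the action has a fixed point, then $\tau(\Sigma)$ has filtration at least $r$. In every case it has filtration at least $r - 1$.
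\end{theorem}

The filtration of a non-zero class in $\pi_* \TMF$ is bounded, and is often very small. This has the following consequences.

\begin{corollary}\label{cor:main}
  Let $\Sigma$ be a homotopy sphere of dimension $n \geq 5$.
  \begin{enumerate}
    \item If $\tau(\Sigma) \neq 0$, then a torus acting effectively on $\Sigma$ has rank at most $24$, and $N(\Sigma) \leq 1176$.
    \item Suppose that $n \equiv 10 \pmod{72}$, or that $n \equiv 6, 8, 14 \pmod{192}$ and $n \neq 6$. Then some exotic $n$-sphere bounds a spin manifold and has no effective action of a torus of rank $3$. Its degree of symmetry is at most $14$.
    \item If $\Sigma$ does not bound a spin manifold, then $N(\Sigma) \leq 2$. If moreover $n \equiv 1 \pmod 8$, then $N(\Sigma) \leq 1$.
  \end{enumerate}
\end{corollary}

By \cite{bmq}, spheres as in (1) exist in more than half of the even dimensions. The last bound in (3) is sharp: in each dimension $8k + 1 \geq 9$, Schultz \cite{schultz-circle} constructed a circle action on a homotopy sphere that does not bound a spin manifold. These spheres therefore have degree of symmetry exactly $1$. We do not settle whether some exotic sphere has $N(\Sigma) = 0$.

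\begin{remark}
  Theorem~\ref{thm:main} has two close ancestors. Knapp \cite{knapp} showed that a compact Lie group of rank $r$, with its invariant framing, has Adams--Novikov filtration at least $r$. There the torus acts freely, and the filtration comes from the transfer. Liu \cite{liu} proved vanishing theorems for the Witten genus from the fact that there are no Jacobi forms of negative index; see \cite{wiemeler} for torus actions. This is the vanishing of $H^0$ of a negative line bundle, and it carries no information about a torsion class such as $\tau(\Sigma)$. We use the vanishing of $H^s$ for all $s < r$.

  The relation between group actions on $\Sigma$ and its class in $\pi_n \mathbb{S}$ was developed by Bredon and Schultz, among others \cite{schultz-survey}. In the direction opposite to ours, Bauer and Quigley \cite{bauer-quigley} use $\mathrm{tmf}$ to produce exotic spheres that do admit free $S^1$- and $S^3$-actions.
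\end{remark}

\subsection{Outline of proof}
Let $T$ be a torus of rank $r$. The mechanism is already visible in the equivariant stable stems.

\begin{theorem}\label{thm:stems}
  Let $V$ be an $n$-dimensional real representation of $T$ with finite kernel. Then every class in the image of
  \[
    \pi_V^T \mathbb{S} \overset{\mathrm{res}}\longrightarrow \pi_n \mathbb{S} \longrightarrow \pi_n \TMF
  \]
  has filtration at least $r$.
\end{theorem}

Indeed, equivariant elliptic cohomology sends $S^V$ to the inverse of an ample line bundle on the $r$-fold power of the elliptic curve, and such a bundle has no cohomology below degree $r$.

If $T$ acts on $\Sigma$ with a fixed point $x$, we would like to apply this with $V = T_x\Sigma$. That would require an equivariant framing of $\Sigma$, and none is given. The fixed set of a finite subgroup whose order is not a prime power need not be a homology sphere, so we have little control over $\KO_T(\Sigma)$.

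What we can control is the Borel construction. Let $E_m = (S^{4m+1})^r$ with its standard free $T$-action, and let $B_m = E_m/T = (\CP^{2m})^r$. Call a class in $\KO_T(X)$ \emph{Borel trivial} if its image in $\KO(X \times_T E_m)$ vanishes for every $m$. The signature theorem will show that $T\Sigma - V$ is Borel trivial, after passing to a finite cover of $T$. It then remains to prove the following.

\begin{theorem}\label{thm:manifold}
  Let $M$ be a closed smooth $T$-manifold of dimension $n$, and let $V$ be an $n$-dimensional real representation of $T$ with finite kernel. If $TM - V$ is Borel trivial, then $M$ has a stable framing whose class in $\pi_n \TMF$ has filtration at least $r$.
\end{theorem}

For this we need a Thom class for a Borel trivial bundle. Such a bundle is a sum of bundles of the form $(1 - t)^\ell \zeta$, where $t$ is a character and $\ell$ is as large as we like. We replace the $\ell$ copies of $t$ by independent characters of an auxiliary torus. The obstruction to a Thom class then lives in the cohomology of a second negative bundle, now on a variety of dimension $\ell$, and so its filtration is as high as we like. No equivariant string orientation is needed.

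\begin{remark}
  Let the circle act on the quaternions by conjugation. The Hopf map $S^7 \to S^4$ is then equivariant, and exhibits $\nu$ as a restricted class with $V = \operatorname{Im}\mathbb{H}$. Its powers show that Theorem~\ref{thm:stems} is sharp for $r \leq 3$.

  The theorem is false for the Adams--Novikov filtration of the sphere itself. The octonionic Hopf map is $G_2$-equivariant, so $\sigma$ is a restricted class with $V = \operatorname{Im}\mathbb{O}$ and $r = 2$, although it has filtration $1$.
\end{remark}

\subsection{Overview}
In Section~\ref{sec:ell} we recall equivariant elliptic cohomology and the descent spectral sequence, and prove Theorem~\ref{thm:stems}. In Section~\ref{sec:thom} we construct Thom classes and prove Theorem~\ref{thm:manifold}. In Section~\ref{sec:tangent} we identify the Borel construction of the tangent bundle of a homotopy sphere. In Section~\ref{sec:spheres} we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:questions} lists some questions.

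In Appendix~\ref{sec:spin} we use the Dirac operator to show that $\alpha$ vanishes on every connected spin manifold of dimension $8k+1$ with an effective action of a $2$-torus. This is used only for the last sentence of Corollary~\ref{cor:main}.

\subsection{Conventions}
\begin{itemize}
  \item Actions on manifolds are smooth. A closed $T$-manifold is a finite $T$-CW complex by \cite{illman}.
  \item The smash product is written $\otimes$, and the Spanier--Whitehead dual is $D$. The Thom spectrum of a virtual bundle $\xi$ over $X$ is $X^\xi$.
  \item We write $\zeta_\R$ for the underlying real bundle of a complex bundle $\zeta$. Characters are multiplied as elements of the representation ring.
  \item Nothing is localized or completed unless we say so.
  \item Homotopy sheaves of a quasi-coherent sheaf, and their cohomology, are taken on the underlying classical stack.
\end{itemize}

\section{Equivariant elliptic cohomology}\label{sec:ell}
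\subsection{Elliptic cohomology}
Let $\E \to \M$ be the universal oriented spectral elliptic curve, so that $\Gamma(\M; \O_\M) = \TMF$. For a torus $T$ of rank $r$ with character lattice $T^\vee$, put
\[
  \E_T = \Hom(T^\vee, \E) \simeq \E \times_\M \cdots \times_\M \E \qquad (r \text{ factors}).
\]
This is flat over $\M$. Its underlying stack is the $r$-fold power of the classical universal curve, and its structure sheaf has $\pi_{2j} = \omega^j$ and no odd homotopy. A homomorphism $\gamma\colon T \to T'$ induces a map $\E_\gamma\colon \E_T \to \E_{T'}$. In particular, a character $\chi$ gives a map $\chi \colon \E_T \to \E$. We write $\O(-0)$ for the ideal sheaf of the identity section of $\E$.

The following is all that we use about equivariant $\TMF$.

\begin{theorem}[{\cite{gepner-meier}; see also \cite{glp}}]\label{thm:gm}
  For each torus $T$ there is an exact symmetric monoidal functor on finite genuine $T$-spectra
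  \[
    \Ell_T\colon (\Sp_T^{\mathrm{fin}})^{\mathrm{op}} \to \QCoh(\E_T)
  \]
  with the following properties.
  \begin{enumerate}
    \item For $\gamma\colon T \to T'$, there is a natural symmetric monoidal equivalence $\E_\gamma^* \Ell_{T'}(X) \simeq \Ell_T(\gamma^* X)$.
    \item For the trivial group, $\Ell(X) = \O_\M \otimes DX$.
    \item For the standard character $z$ of the circle, $\Ell_{S^1}(S^z) = \O(-0)$.
  \end{enumerate}
\end{theorem}

We set $\TMF_T^i(X) = \pi_{-i} \Gamma(\E_T; \Ell_T(X))$. For a virtual complex representation $W = \sum n_\chi \chi$, define a line bundle on the underlying stack of $\E_T$ by
\[
  L_W = \bigotimes_\chi \bigl(\chi^* \O(-0)\bigr)^{n_\chi}.
\]
By the theorem, $\Ell_T(S^W)$ is locally free of rank one with $\pi_0 = L_W$. Hence
\begin{equation}\label{eq:twist}
  \pi_t \Ell_T(X \otimes S^W) \cong \pi_t \Ell_T(X) \otimes L_W.
\end{equation}

\subsection{The descent spectral sequence}
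Choose an \'etale cover $U \to \E_T$ with $U$ affine. The diagonal of $\E_T$ is affine, so every term of the \v{C}ech nerve $U^\bullet$ is affine. For $\F \in \QCoh(\E_T)$ and $m \geq 0$, let
\[
  \Gamma_m(\F) = \Tot^m \Gamma(U^\bullet; \F),
\]
and put $\Gamma_{-1} = 0$. The tower $\{\Gamma_m(\F)\}$ has limit $\Gamma(\F)$, and its spectral sequence is the descent spectral sequence
\[
  E_2^{s,t} = H^s(\E_T; \pi_t \F) \Rightarrow \pi_{t-s} \Gamma(\F).
\]
A class in $\pi_* \Gamma(\F)$ has \emph{filtration at least $s$} if it maps to zero in $\pi_* \Gamma_{s-1}(\F)$.

\begin{lemma}\label{lem:natural}
  The filtration does not depend on $U$. It does not decrease under restriction $\TMF_{T'}^*(X) \to \TMF_T^*(\gamma^* X)$ along a homomorphism $\gamma$.
\end{lemma}

\begin{proof}
  The $s$th graded piece of the filtration embeds in $E_\rho^{s,*}$ for large $\rho$. A refinement of covers induces an isomorphism on $E_2$, hence on all later pages, so it preserves the filtration exactly. Any two covers have a common refinement. For the second statement, use a cover of $\E_T$ that refines the pullback of the chosen cover of $\E_{T'}$.
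\end{proof}

\begin{lemma}\label{lem:tower}
  Suppose $\F$ has a filtration with $c$ layers, and that each layer $\G$ satisfies $H^s(\E_T; \pi_t \G) = 0$ for all $s < \ell$ and all $t$. If $m + c \leq \ell$, then
  \[
    \pi_* \Gamma_{m + c}(\F) \to \pi_* \Gamma_m(\F)
  \]
  is zero.
\end{lemma}

\begin{proof}
  First let $c = 1$. Suppose $y \in \pi_* \Gamma_{m+1}(\F)$ has non-zero image in $\Gamma_m(\F)$, and let $s \leq m$ be minimal such that its image in $\Gamma_s(\F)$ is non-zero. This image comes from a class in $E_1^{s,*}$, which is a $d_1$-cycle because $y$ provides a lift to $\Gamma_{s+1}(\F)$. Since $E_2^{s,*} = 0$, the class is a $d_1$-boundary. It therefore maps to zero in $\Gamma_s(\F)$, a contradiction.

  In general, take a cofiber sequence $\F' \to \F \to \G$, where $\G$ is one layer and $\F'$ has $c - 1$ layers. A class in $\pi_*\Gamma_{m+c}(\F)$ dies in $\Gamma_{m+c-1}(\G)$, so its image in $\Gamma_{m+c-1}(\F)$ lifts to $\Gamma_{m+c-1}(\F')$. By induction, the lift dies in $\Gamma_m(\F')$.
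\end{proof}

Each $\Gamma_m$ is a finite limit of exact lax symmetric monoidal functors, so it is again exact and lax symmetric monoidal. Thus
\[
  h_m^i(X) = \pi_{-i} \Gamma_m(\Ell_T(X))
\]
is a multiplicative cohomology theory on finite $T$-spectra. There are multiplicative maps $\TMF_T^* \to h_m^* \to h_{m-1}^*$.

Pulling $U$ back along the identity section gives an affine \'etale cover of $\M$. Let $\TMF_{(m)}$ denote the ring spectrum $\Gamma_m(\O_\M)$ formed with this cover. By Theorem~\ref{thm:gm}, there is a multiplicative map
\[
  h_m^*(X) \to \TMF_{(m)}^*(X),
\]
compatible with the maps above. We call the image of a class its \emph{underlying class}.

\subsection{Representation spheres}
\begin{lemma}\label{lem:negative}
  If $V$ is a real representation of $T$ with finite kernel, then the map $h_r^*(S^V) \to h_{r-1}^*(S^V)$ is zero.
\end{lemma}

\begin{proof}
  Write $V = \R^d \oplus W$, where $W = \chi_1 \oplus \cdots \oplus \chi_a$ is complex. By \eqref{eq:twist}, each non-zero homotopy sheaf of $\Ell_T(S^V)$ has the form $L_W \otimes \omega^j$.

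  The $\chi_i$ span $T^\vee \otimes \Q$, so the homomorphism $(\chi_1, \ldots, \chi_a)\colon \E_T \to \E^a$ of classical abelian schemes is finite. The bundle $L_W^{-1}$ is the pullback of an ample bundle along it, so $L_W^{-1}$ is ample relative to $\M$.

  On an abelian variety of dimension $r$, in any characteristic, the inverse of an ample line bundle has cohomology only in degree $r$ \cite[\S16]{mumford}. By cohomology and base change, the direct images of $L_W$ on $\M$ vanish below degree $r$. The Leray spectral sequence gives $H^s(\E_T; L_W \otimes \omega^j) = 0$ for $s < r$. Now apply Lemma~\ref{lem:tower} with $c = 1$, $\ell = r$ and $m = r - 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stems}]
  Given $f\colon S^V \to \mathbb{S}$, the class $f^*(1) \in h_{r-1}^0(S^V)$ comes from $h_r^0(S^V)$, so it is zero. Its underlying class is the image of $\mathrm{res}(f)$ in $\pi_n \TMF_{(r-1)}$.
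\end{proof}

\section{Thom classes}\label{sec:thom}
Let $X$ be a finite $T$-CW complex and $\xi$ a virtual real $T$-vector bundle over $X$. A non-equivariant stable trivialization $\varphi$ of $\xi$ gives a non-equivariant map
\[
  X^\xi \simeq \Sigma^\infty_+ X \to \mathbb{S},
\]
and hence a class $u_\varphi \in \TMF_{(m)}^0(X^\xi)$. The goal of this section is to prove the following.

\begin{proposition}\label{prop:thom}
  Suppose $\xi$ is Borel trivial, and let $m \geq 0$. Then there is a class $u \in h_m^0(X^\xi)$ whose underlying class is $u_\varphi$ for some $\varphi$.
\end{proposition}

\subsection{Borel trivial bundles}
Let $t_1, \ldots, t_r$ be a basis of $T^\vee$. The augmentation ideal $I \subset R(T)$ is generated by the elements $1 - t_a$.

\begin{lemma}\label{lem:divisible}
  If $\xi$ is Borel trivial, then for every $\ell$ there are $\zeta_1, \ldots, \zeta_r \in K_T(X)$ such that
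  \[
    \xi = \sum_{a=1}^r \bigl((1 - t_a)^\ell \zeta_a\bigr)_\R \quad \text{in } \KO_T(X).
  \]
\end{lemma}

\begin{proof}
  Let $I_O \subset RO(T)$ be the augmentation ideal. The completion theorem for real $K$-theory \cite[\S7]{atiyah-segal} identifies $\lim_m \KO(X \times_T E_m)$ with the $I_O$-adic completion of $\KO_T(X)$. So $\xi \in I_O^{j} \KO_T(X)$ for every $j$.

  The ideal $I_O$ is spanned by the elements $(\chi - 1)_\R$, and complexification maps $I_O$ into $I$. For any $b \in \KO_T(X)$, we have $(\chi - 1)_\R \cdot b = ((\chi - 1)\, b_\C)_\R$. It follows that $\xi \in (I^j K_T(X))_\R$ for every $j$. Finally, $I^{r \ell}$ is contained in the ideal generated by the $(1 - t_a)^\ell$.
\end{proof}

We also need the following standard form of the theorem of the cube. Its use to trivialize Thom sheaves goes back to \cite{ahs}.

\begin{lemma}\label{lem:cube}
  Let $a, b, c, \chi$ be characters of a torus. Then $L_{(1-a)(1-b)(1-c)\chi}$ is trivial.
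\end{lemma}

\begin{proof}
  For $\chi = 1$, this is the theorem of the cube \cite[Theorem I.1.3]{faltings-chai} for $\O(-0)$, pulled back along $(a, b, c)$. The general case follows from the identity $(1 - c)\chi = (1 - c\chi) - (1 - \chi)$.
\end{proof}

\subsection{The auxiliary torus}
Fix $\zeta \in K_T(X)$ and $\ell \geq 3$. Let $T' = T \times (S^1)^\ell$, let $z_1, \ldots, z_\ell$ be the standard characters of the second factor, and put $Z = z_1 \oplus \cdots \oplus z_\ell$. Let $T'$ act on $X$ through $T$, and consider the virtual $T'$-bundle
\[
  \xi' = (\Lambda^{\mathrm{even}} Z - \Lambda^{\mathrm{odd}} Z) \otimes \zeta = (1 - z_1) \cdots (1 - z_\ell)\, \zeta.
\]

\begin{lemma}\label{lem:high}
  Let $d$ be the dimension of $X$ as a $T$-CW complex, and suppose $\ell \geq m + d + 1$. Then every class in $\TMF_{T'}^*(X^{\xi'} \otimes S^Z)$ has filtration at least $m + 1$.
\end{lemma}

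\begin{proof}
  Filter $X$ by its skeleta. Every character of a closed subgroup $H \subset T$ extends to $T$. So over a cell $T/H \times D^j$, the bundle $\zeta$ is isomorphic to the trivial bundle on some virtual representation $W$ of $T$. It follows that $X^{\xi'} \otimes S^Z$ has a filtration with $d + 1$ layers, each of which is a finite sum of spectra
  \[
    Y = \Sigma^j (T/H)_+ \otimes S^{(1 - z_1) \cdots (1 - z_\ell) W} \otimes S^Z.
  \]

  Let $p\colon \E_{T'} = \E_T \times_\M \E^\ell \to \E_T$ be the projection, which is flat. By Theorem~\ref{thm:gm}(1), we have $\Ell_{T'}((T/H)_+) = p^* \Ell_T((T/H)_+)$. By Lemma~\ref{lem:cube}, the line bundle attached to $(1 - z_1) \cdots (1 - z_\ell) W$ is trivial. So \eqref{eq:twist} gives
  \[
    \pi_t \Ell_{T'}(Y) \cong p^* \mathcal{N} \otimes L_Z
  \]
  for some quasi-coherent sheaf $\mathcal{N}$ on the underlying stack of $\E_T$.

  Now $L_Z$ is the external product of $\ell$ copies of $\O(-0)$. The derived direct image of $\O(-0)$ on $\M$ is a line bundle placed in cohomological degree $1$. By the K\"unneth formula, $Rp_* L_Z$ is a line bundle placed in degree $\ell$. By the projection formula, $R^s p_*(p^*\mathcal{N} \otimes L_Z) = 0$ for $s < \ell$. Therefore
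  \[
    H^s(\E_{T'}; \pi_t \Ell_{T'}(Y)) = 0 \quad \text{for } s < \ell.
  \]
  Lemma~\ref{lem:tower} with $c = d + 1$ shows that the map $\Gamma_{m + d + 1} \to \Gamma_m$ is zero on homotopy groups for the sheaf $\Ell_{T'}(X^{\xi'} \otimes S^Z)$. The map $\Gamma \to \Gamma_m$ factors through it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:thom}]
  Choose $\ell \geq \max(3, m + d + 1)$. We first treat the bundle $\xi = ((1 - t)^\ell \zeta)_\R$, where $t$ is a character of $T$. Consider the cofiber sequence of $T'$-spectra
  \[
    X^{\xi'} \otimes S(Z)_+ \to X^{\xi'} \to X^{\xi'} \otimes S^Z.
  \]
  The first term is the Thom spectrum of $\xi'$ over $X \times S(Z)$. Over $S(Z)$, Clifford multiplication is an equivariant isomorphism $\Lambda^{\mathrm{even}} Z \cong \Lambda^{\mathrm{odd}} Z$. This trivializes $\xi'$ equivariantly, and so gives a map $X^{\xi'} \otimes S(Z)_+ \to \mathbb{S}$. Let
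  \[
    v \in \TMF_{T'}^0(X^{\xi'} \otimes S(Z)_+)
  \]
  be the pullback of $1$. By Lemma~\ref{lem:high}, its coboundary $\delta v \in \TMF_{T'}^1(X^{\xi'} \otimes S^Z)$ has filtration at least $m + 1$.

  Now restrict along $\gamma = (\mathrm{id}, t, \ldots, t)\colon T \to T'$, which takes $\xi'$ to $\xi$. By Lemma~\ref{lem:natural}, the class $\delta \gamma^* v$ still has filtration at least $m + 1$, so it vanishes in the theory $h_m^*$. Hence the image of $\gamma^* v$ in $h_m^0(X^\xi \otimes S(\gamma^* Z)_+)$ extends to a class $u \in h_m^0(X^\xi)$.

  To find the underlying class of $u$, forget the action and pick a point $e \in S(Z)$. The composite $X \times \{e\} \to X \times S(Z) \to X$ is the identity. So the underlying class is $u_\varphi$, where $\varphi$ is the trivialization given by Clifford multiplication by $e$.

  In general, Lemma~\ref{lem:divisible} gives an equivariant stable isomorphism between $\xi$ and a sum $\xi_1 + \cdots + \xi_r$ of bundles of the kind just treated. Multiply their classes, and pull back along the diagonal $X^\xi \to X^{\xi_1} \otimes \cdots \otimes X^{\xi_r}$. The underlying class of the result is the class of the sum of the trivializations.
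\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}]
  Put $\xi = V - TM$. Suspending the equivariant Pontryagin--Thom collapse $\mathbb{S} \to M^{-TM}$ gives a map $c\colon S^V \to M^\xi$. Choose $u \in h_r^0(M^\xi)$ and $\varphi$ as in Proposition~\ref{prop:thom}.

  Together with a basis of $V$, the trivialization $\varphi$ is a stable framing of $M$. The underlying class of $c^* u \in h_r^0(S^V)$ is $c^* u_\varphi$, which is the image of the framed bordism class $[M, \varphi]$ in $\pi_n \TMF_{(r)}$. By Lemma~\ref{lem:negative}, the class $c^* u$ maps to zero in $h_{r-1}^0(S^V)$. So $[M, \varphi]$ maps to zero in $\pi_n \TMF_{(r-1)}$.
\end{proof}

\section{Identification of the tangent bundle}\label{sec:tangent}
Let $T$ act on a homotopy $n$-sphere $\Sigma$, where $n \geq 5$. Suppose $x$ is a fixed point, and put $V = T_x \Sigma$ and $\xi = T\Sigma - V$.

\begin{proposition}\label{prop:tangent}
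  If the representation $V$ lifts to $\mathrm{Spin}(n)$, then $\xi$ is Borel trivial.
\end{proposition}

Fix $m$, and let $p\colon \Sigma_m = \Sigma \times_T E_m \to B_m$ be the associated sphere bundle. We keep the names $V$ and $\xi$ for the induced bundles on $B_m$ and $\Sigma_m$.

The point $x$ gives a section $B_m \subset \Sigma_m$, on which $\xi$ vanishes. So $\xi$ lies in the summand $\KO^0(\Sigma_m, B_m)$ of $\KO^0(\Sigma_m)$. Collapsing the complement of an invariant disk around $x$ gives a $T$-map
\[
  (\Sigma, x) \to (S^V, 0) \cong (S^V, \infty),
\]
which is a non-equivariant homotopy equivalence. Hence $\Sigma_m / B_m$ is equivalent to the Thom space $B_m^V$.

We first work rationally. The signature theorem has long been used in this way to constrain actions on spheres; see for example \cite{ewing}.

\begin{lemma}\label{lem:rational}
  The class $\xi \in \KO^0(\Sigma_m)$ is torsion.
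\end{lemma}

\begin{proof}
  The vertical tangent bundle of $p$ is $p^* V + \xi$. Write $\mathcal{L}$ for the total Hirzebruch $L$-class, and $p_!$ for integration over the fiber. We claim that
  \[
    p_! \mathcal{L}(p^* V + \xi) = 0 \quad \text{in } H^*(B_m; \Q).
  \]
  For $n$ odd, this holds because $B_m$ has no odd cohomology. For $n$ even, the signature theorem for families \cite{atiyah-signature} identifies this class, up to a power of $2$ in each degree, with the Chern character of a virtual bundle formed from the middle cohomology of the fibers. That cohomology is zero.

  Since $p_!(1) = 0$, the claim says that $\mathcal{L}(V) \cdot p_!(\mathcal{L}(\xi) - 1) = 0$. The class $\mathcal{L}(V)$ is a unit. The class $\mathcal{L}(\xi) - 1$ lies in $H^*(\Sigma_m, B_m; \Q)$, on which $p_!$ is injective by the Thom isomorphism. So $\mathcal{L}(\xi) = 1$.

  The coefficient of the $j$th Pontryagin class in $\mathcal{L}_j$ is non-zero. By induction, all rational Pontryagin classes of $\xi$ vanish. As $\xi$ has virtual dimension $0$ and $\Sigma_m$ is a finite complex, $\xi$ is torsion.
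\end{proof}

\begin{lemma}\label{lem:free}
  The reduced groups $\widetilde{\KO}^*(B_m)$ are torsion-free.
\end{lemma}

\begin{proof}
  The quotient $\CP^{2j}/\CP^{2j-2}$ is stably $\Sigma^{4j-2} C\eta$, and $\KO \otimes C\eta \simeq \KU$. So the $\KO$-module $\KO \otimes D\CP^{2m}$, formed with the reduced suspension spectrum, has a filtration whose layers are even suspensions of $\KU$. The filtration splits, because $\KU^1(C\eta) = 0$.

  The reduced suspension spectrum of $B_m$ is a finite sum of spectra $\CP^{2m} \otimes Y$, where $Y$ is a finite spectrum with only even cells. So $\widetilde{\KO}^*(B_m)$ is a finite sum of shifts of the torsion-free groups $\KU^*(Y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tangent}]
  Since $V$ is spin, there is a Thom isomorphism
  \[
    \KO^0(\Sigma_m, B_m) \cong \KO^{-n}(B_m) = \KO^{-n}(*) \oplus \widetilde{\KO}^{-n}(B_m).
  \]
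  The first component of $\xi$ is its restriction to a fiber of $p$. This is zero because homotopy spheres are stably parallelizable \cite[Theorem 3.1]{kervaire-milnor}. The second component is torsion by Lemma~\ref{lem:rational}, so it is zero by Lemma~\ref{lem:free}.
\end{proof}

\section{Actions on exotic spheres}\label{sec:spheres}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Suppose first that there is a fixed point $x$. This is automatic for $n$ even, since the fixed set has Euler characteristic $2$. The action is effective and $\Sigma$ is connected, so $V = T_x \Sigma$ is faithful.

  Precompose the action with the squaring map $T \to T$. Then $V$ has finite kernel, and it lifts to $\mathrm{Spin}(n)$ because all its weights are divisible by $2$. By Proposition~\ref{prop:tangent} and Theorem~\ref{thm:manifold}, there is a stable framing of $\Sigma$ whose class in $\pi_n\TMF$ has filtration at least $r$. That class is $\pm\tau(\Sigma)$.

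  In general, it suffices to find a subtorus of rank $r - 1$ with a fixed point. Its existence is a theorem of Borel, and we recall the argument. There are finitely many isotropy groups. If all of them had dimension at most $r - 2$, then a generic subtorus $T_0$ of rank $2$ would act with finite isotropy groups, and $H^*_{T_0}(\Sigma; \Q)$ would be finite-dimensional. But by the Gysin sequence it contains the quotient of $H^*(BT_0; \Q) = \Q[x_1, x_2]$ by a single element of positive degree, and this quotient is infinite-dimensional.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  (1) The $E_\infty$ page of the descent spectral sequence of $\TMF$ vanishes in filtrations $s \geq 24$ \cite{bauer,cdvn}. So Theorem~\ref{thm:main} gives $r \leq 24$. By the classification, a compact Lie group of rank at most $24$ has dimension at most $\dim \mathrm{Spin}(49) = 1176$.

  (2) At the prime $3$, the class $\Delta^{3i} \beta \in \pi_{72i + 10}\TMF$ is non-zero and has filtration $2$. At the prime $2$, the same is true of
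  \[
    \Delta^{8i} \nu^2 \in \pi_{192i + 6}\TMF, \qquad \Delta^{8i} \varepsilon \in \pi_{192 i + 8}\TMF, \qquad \Delta^{8i} \kappa \in \pi_{192 i + 14}\TMF;
  \]
  see \cite{bauer}. For every $i \geq 0$, these classes lie in the image of $\pi_* \mathbb{S}$, by \cite{belmont-shimomura} at $3$ and by \cite{bmq} at $2$. We choose lifts of $3$-power and $2$-power order respectively.

  A class in $\pi_n \mathbb{S}$ with $n \geq 5$ is represented by a framed homotopy sphere unless $n \equiv 2 \pmod 4$ and its Kervaire invariant is non-zero \cite{kervaire-milnor}. That invariant vanishes on classes of odd order, and it vanishes unless $n + 2$ is a power of $2$ \cite{browder}. This leaves $n = 6$, which we have excluded, and $n = 14$. In the latter case we may add $\sigma^2$, which has Kervaire invariant one and maps to zero in $\pi_*\TMF$.

  We obtain an even-dimensional sphere $\Sigma$ for which $\tau(\Sigma)$ is non-zero of filtration $2$. By Theorem~\ref{thm:main}, a compact Lie group acting effectively on $\Sigma$ has rank at most $2$, hence dimension at most $\dim G_2 = 14$. Finally, $\alpha(\Sigma) = 0$: either $n \not\equiv 1, 2 \pmod 8$, or the framed class of $\Sigma$ has odd order. So $\Sigma$ bounds a spin manifold \cite{abp}.

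  (3) Here $\alpha(\Sigma) \neq 0$ by \cite{abp}, so $n = 8k + i$ with $i \in \{1, 2\}$. There is a ring map $\TMF \to \KO((q))$ \cite[Appendix A]{hill-lawson}. Taking the constant term gives a map of spectra $\TMF \to \KO$ that preserves units, and so sends $\tau(\Sigma)$ to $\alpha(\Sigma)$.

  Now complete at $2$. The descent spectral sequence of $\TMF$ is its Adams--Novikov spectral sequence \cite[\S2.3]{chua}, and the non-zero class in $\pi_{8k+i} \KO$ has Adams--Novikov filtration $i$. So $\tau(\Sigma)$ is non-zero and has filtration at most $i$. In both cases Theorem~\ref{thm:main} gives $r \leq 2$. If $i = 1$, then Theorem~\ref{thm:spin} improves this to $r \leq 1$. A compact connected group acting effectively on $\Sigma$ is a torus \cite{lawson-yau}, so these are bounds on $N(\Sigma)$.
\end{proof}

\section{Further questions}\label{sec:questions}
\begin{itemize}
  \item Is there an exotic sphere with no circle action? Theorem~\ref{thm:main} cannot produce one, because every torsion class in $\pi_* \TMF$ has positive filtration.
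  \item Does $\tau(\Sigma)$ have filtration at least $r$ for actions without fixed points as well? The filtration of a non-zero class has the same parity as $n$, so the only case left is $n$ odd and $r$ even.
  \item At primes $p \geq 5$, the $\beta$-family maps to zero in $\pi_*\TMF$. Is the degree of symmetry of the corresponding spheres bounded?
\end{itemize}

\appendix
\section{Spin manifolds of dimension \texorpdfstring{$8k+1$}{8k+1}}\label{sec:spin}
Theorem~\ref{thm:main} leaves open the possibility that a $2$-torus acts without fixed points on a sphere of dimension $8k + 1$ with $\alpha \neq 0$. We exclude this here, by an argument that applies to all spin manifolds.

\begin{theorem}\label{thm:spin}
  Let $M$ be a closed connected spin manifold of dimension $n \equiv 1 \pmod 8$. If a torus of rank $2$ acts effectively on $M$, then $\alpha(M) = 0$.
\end{theorem}

We use the deformation of the Dirac operator from Witten's proof \cite{witten} of the Atiyah--Hirzebruch vanishing theorem. The point is to carry it out uniformly over all directions in the Lie algebra.

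Choose an invariant metric. After precomposing with the squaring map, the torus $T$ acts on the complex spinor bundle, and acts on $M$ with finite kernel. Let $c$ be Clifford multiplication, with $c(v)^2 = -|v|^2$, and let $D$ now denote the Dirac operator.

Fix a Euclidean norm $\|\cdot\|$ on the Lie algebra $\mathfrak{t}$. We identify $K \in \mathfrak{t}$ with its Killing field, and write $|K|$ for the pointwise length of that field. The self-adjoint elliptic operator
\[
  D_K = D + i\, c(K)
\]
commutes with $T$. Let $\mathcal{H}$ be the space of $T$-invariant $L^2$ spinors.

\begin{lemma}\label[lemma]{lem:invertible}
  The operator $D_K$ is invertible on $\mathcal{H}$ whenever $\|K\|$ is large enough.
\end{lemma}

\begin{proof}
  Since $K$ is a Killing field, we have $Dc(K) + c(K)D = c(dK^\flat) - 2\nabla_K$. The infinitesimal action of $K$ on spinors is $\nabla_K - \frac14 c(dK^\flat)$ \cite{bourguignon-gauduchon}. So on $\mathcal{H}$,
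  \[
    D_K^2 = D^2 + |K|^2 + \tfrac{i}{2}\, c(dK^\flat).
  \]
  If the skew endomorphism $\nabla K$ has non-zero eigenvalues $\pm i a_j$, then $c(dK^\flat)$ has norm at most $2 \sum |a_j|$. This is the trace norm $|\nabla K|_1$. By the Lichnerowicz formula, every smooth $\psi \in \mathcal{H}$ satisfies
  \begin{equation}\label{eq:bochner}
    \int |D_K \psi|^2 \geq \int |\nabla \psi|^2 + \bigl(|K|^2 - \tfrac12 |\nabla K|_1 + \tfrac14 \mathrm{scal}\bigr) |\psi|^2.
  \end{equation}
  For any vector field $Y$, integration by parts gives
  \begin{equation}\label{eq:parts}
    \int |\nabla \psi|^2 \geq \int (\dv Y - |Y|^2)\, |\psi|^2.
  \end{equation}

  Write $K = tP$ with $\|P\| = 1$ and $t > 0$, and put $B = \nabla P$. A non-zero Killing field on a connected manifold has non-zero $1$-jet at every point. By compactness, there is a $\delta > 0$ with $|P| + |B|_1 \geq \delta$ at all points and for all $P$. Put $\epsilon = \delta/(6n)$ and
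  \[
    J = B^* (\epsilon^2 + BB^*)^{-1/2}.
  \]
  This endomorphism depends smoothly on $P$ and on the point of $M$, and it has operator norm at most $1$. Since $\sigma^2/\sqrt{\epsilon^2 + \sigma^2} \geq \sigma - \epsilon$ for $\sigma \geq 0$, we have $\tr(JB) \geq |B|_1 - n\epsilon$. Hence
  \[
    \dv(JP) \geq |B|_1 - n \epsilon - C |P|
  \]
  for a constant $C$ independent of $P$.

  Take $Y = \frac34 t JP$ in \eqref{eq:parts} and substitute into \eqref{eq:bochner}. We get $\int |D_K\psi|^2 \geq \int f |\psi|^2$, where
  \begin{align*}
    f &= \tfrac{7}{16} t^2 |P|^2 + \tfrac{t}{4}\bigl(|B|_1 - 3n\epsilon - 3C|P|\bigr) + \tfrac14 \mathrm{scal} \\
      &\geq \tfrac{t\delta}{8} + \Bigl(\tfrac{7}{16} (t|P|)^2 - \tfrac{1 + 3C}{4}\, t|P|\Bigr) + \tfrac14 \mathrm{scal}.
  \end{align*}
  The last two terms are bounded below independently of $t$ and $P$. So $f > 0$ for large $t$, uniformly in $P$. Then $D_K$ is injective on $\mathcal{H}$, hence invertible.
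\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spin}]
  In dimensions $n \equiv 1 \pmod 8$, we have $\alpha(M) = \dim_\C \ker D \bmod 2$ \cite[\S II.7]{lawson-michelsohn}. Moreover, the spinor bundle has an antilinear involution $j$ that commutes with $\nabla$ and with $T$, and anticommutes with Clifford multiplication \cite[\S1.7]{friedrich}. Thus
  \[
    -j D_K j^{-1} = D_{-K}.
  \]
  The map $j$ exchanges opposite weight spaces of $\ker D$. So it suffices to show that $\ker D \cap \mathcal{H}$ has even dimension. From now on, all operators are restricted to $\mathcal{H}$.

  The bounded self-adjoint perturbations of $D$ form an affine space of self-adjoint operators with compact resolvent. For invertible $A$ and $A'$ in this space, the spectral flow $\sfl(A, A')$ is therefore independent of the path from $A$ to $A'$. It is additive, and it changes sign under the involution $A \mapsto -jAj^{-1}$.

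  Take $K$ with $\|K\|$ large. Because $\mathfrak{t}$ has dimension $2$, we can join $-K$ to $K$ by a half circle. Lemma~\ref{lem:invertible} then gives $\sfl(D_{-K}, D_K) = 0$.

  Now choose $a > 0$ so small that $D$ has no non-zero eigenvalue in $[-a, a]$. The involution exchanges $D_K$ with $D_{-K}$, and $D + a$ with $D - a$. So $\sfl(D_{-K}, D - a) = \sfl(D + a, D_K)$, and
  \[
    0 = \sfl(D_{-K}, D_K) = \sfl(D - a, D + a) + 2\, \sfl(D + a, D_K).
  \]
  The first term on the right is $\dim_\C (\ker D \cap \mathcal{H})$, which is therefore even.
\end{proof}

\end{document}
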